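\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\z}{\zeta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Liapunov constants for monodromic singular points]
{Liapunov constants for every monodromic singular point of a planar
analytic vector field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 34C05. Secondary 34C07, 34M40.}
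\keywords{degenerate center, Liapunov constants, algebraic solvability,
finite determinacy}

\begin{abstract}
We extend the Poincar\'e--Liapunov criterion for a center to every
monodromic singular point of a planar analytic vector field, however
degenerate. Once a suitable finite jet is fixed, the centers are the
common zeros of a sequence of polynomials, each involving finitely many
of the remaining Taylor coefficients. Hence every focus is recognized by
a finite jet, and being a center is a formal invariant. We also
construct a focus whose Dulac series is the identity and whose stability
is not determined by any finite jet.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{s1}

The {\it center problem} asks for conditions on the coefficients of a
planar vector field that decide whether the orbits near a singular point
are closed. We study it for real analytic vector fields with an isolated
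singular point at the origin.

The origin is {\it monodromic} if no orbit tends to it with a definite
tangent. The nearby orbits then turn around it and define a Poincar\'e
map. The origin is a {\it center} if this map is the identity, and a
{\it focus} if all the nearby orbits spiral to it in forward time, or
all in backward time. By the finiteness theorem of \'Ecalle \cite{Ec}
and Ilyashenko \cite{I91} there is no other possibility. For the systems
$\dot x=-y+\cdots$, $\dot y=x+\cdots$ the following criterion is
classical.

\medskip
\noindent{\bf Poincar\'e--Liapunov Theorem.} {\it There are polynomials
$V_1,V_2,\dots$, each in finitely many Taylor coefficients of the
nonlinear terms, such that the origin is a center if and only if all the
$V_j$ vanish.}
\medskip

Giacomini, Gin\'e and Llibre \cite{GGL} looked for a comparable method
at nilpotent and degenerate points, one that uses only a finite jet at
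each step. They proposed to approximate the singular point by linear
type centers, and showed that their approximation misses some degenerate
centers.

There are two obstacles to a general criterion. First, the center
conditions can be transcendental in the coefficients of lowest order
\cite{I72}. Second, when there are characteristic directions the
Poincar\'e map need not be analytic. It has an asymptotic {\it Dulac
series}, studied by Medvedeva, who proved the analytic solvability of
the problem in each member of a family of semialgebraic classes covering
the monodromic germs \cite{Me1}; see also \cite{Me2}. The Dulac series
detects all the foci when the desingularization has only hyperbolic
corners \cite{I84}, but semi-hyperbolic corners produce exponentially
small terms that it ignores. \'Ecalle \cite{Ec} records these terms in a
transseries. Which of them are comparable, and so can cancel, may depend
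on the whole Taylor series of the field, and conditions on finite jets
do not follow directly. Garc\'{\i}a and Gin\'e \cite{GG1,GG2} have
recently treated points without curves of zero angular speed, and they
describe the problem with characteristic directions as open.

We show that the first obstacle is confined to a finite jet and that the
second can be overcome. Let $\cX_k(X_0)$ be the set of germs of analytic
vector fields with the same Taylor polynomial of degree $k$ as $X_0$.

\begin{theorem}[{\bf Monodromic Center Theorem}]\label{t1}
Let the origin be a monodromic singular point of the analytic vector
field $X_0$. There are an integer $k$ and real polynomials
$V_1,V_2,\dots$, each in finitely many Taylor coefficients of order
greater than $k$, with the following property. For every
$X\in\cX_k(X_0)$ the origin is monodromic, and it is a center if and
only if $V_j(X)=0$ for all $j$.
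\end{theorem}

No assumption is made on the Newton diagram, the characteristic
directions or the desingularization. Thus the center problem is always
algebraically solvable over a finite jet, as it is over the $1$--jet in
the classical case.

\begin{corollary}\label{c2}
Let the origin be a monodromic singular point of the analytic vector
field $X_0$.
\begin{itemize}
\item[(a)] If it is not a center, then for some $k$ no field of
$\cX_k(X_0)$ has a center at the origin.
\item[(b)] With $k$ as in Theorem \ref{t1}, finitely many of the $V_j$
characterize the centers among the polynomial fields of any given degree
in $\cX_k(X_0)$.
\item[(c)] If it is a center, then every analytic field formally
orbitally equivalent to $X_0$ has a center.
\item[(d)] If $X_0$ is formally orbitally equivalent to a formal field
invariant under $(x,y,t)\mapsto(x,-y,-t)$, then it has a center.
\end{itemize}
\end{corollary}

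Theorem \ref{t1} and Corollary \ref{c2} are proved in Section \ref{s4}.
Dumortier \cite{Du} showed that a finite jet determines the phase
portrait of an isolated analytic singular point having a characteristic
orbit. Statement (a) is the corresponding result for foci, up to the
direction of time. By the next theorem this last restriction is
necessary, and the coefficients of the Dulac series cannot serve as the
$V_j$.

\begin{theorem}\label{t3}
There is an analytic vector field $X$ with a focus at the origin such
that:
\begin{itemize}
\item[(a)] on every non-horizontal ray the Poincar\'e map satisfies
$0<|\Pi(r)-r|=O(e^{-c/r^2})$ for some $c>0$;
\item[(b)] for every $k$ the set $\cX_k(X)$ contains both a stable focus
and an unstable focus.
\end{itemize}
\end{theorem}

Theorem \ref{t3} is proved in Section \ref{s5}. Flat displacements were
known for polycycles on analytic surfaces, see \cite[\S0.3]{I91}. We do
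not know whether a polynomial field can have the properties of Theorem
\ref{t3}. We also give no bound for the integer $k$ of Theorem \ref{t1}.

The main device in the proof of Theorem \ref{t1} is to freeze the
initial point of the orbit and multiply the smallest exponentials in the
Poincar\'e map by powers of $e^{-t}$. The resulting function of $t$ is
quasianalytic, and the coefficients of its expansion involve one level
of exponentials fewer. An induction then follows these coefficients as
the vector field varies.

Several ingredients have earlier sources. The decomposition by depth and
the use of one-sided complex normalizations come from Ilyashenko
\cite{I91}, see also \cite{Ye1}. Small quantities are treated as
independent variables in the o-minimal approach of \cite{DS,KRS}, and
the elimination of the dominant scale is familiar from exp--log
asymptotics \cite{Sh}. Lemma \ref{lPL} is a variant of the
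Phragm\'en--Lindel\"of theorem for cochains \cite{I91} and of the
relative Watson lemma \cite{MaR}. We use neither the finiteness theorem,
whose proof in \cite{I91} has been questioned \cite{Ye2}, nor the
uniform bounds announced in \cite{OA}. Finiteness is needed only to call
a monodromic point that is not a center a focus.

\section{The Poincar\'e map of a monodromic singular point}\label{s2}

The letters $C$ and $c$ denote positive constants, which may change from
line to line and may depend on the vector field. We write
$\cX_k=\cX_k(X_0)$. A function on $\cX_k$ with values in a vector space
is {\it polynomial} if it is a finite sum of fixed vectors multiplied by
polynomials in finitely many Taylor coefficients.

\subsection*{A quasianalytic class}
Put
\[
\Omega_C=\{t\in\C:\re t\ge C\sqrt{1+|t|}\},\qquad
S(q,\theta)=\{t:-\theta<q\im t<\pi+\theta\}.
\]
For $\z_0\in\C$ let $\cQ(\z_0)$ consist of the $C^\infty$ functions
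$f(\z,t)$, defined on $U\times\Omega_C$ for some $C$ and some disc $U$
centered at $\z_0$, with the following properties.
\begin{itemize}
\item[(Q1)] There is an expansion $f\sim\sum_s f_s(\z)e^{-st}$ with
$f_s$ holomorphic, $s$ real, and finitely many $s$ below any bound. For
each $N$, the difference $f-\sum_{s\le N}f_se^{-st}$ and each of its
partial derivatives are $O(e^{-N\re t})$.
\item[(Q2)] There are $\theta,c>0$ and finitely many $q_i>0$ such that
$\partial f/\partial\bar\z$, $\partial f/\partial\bar t$ and each of
their partial derivatives are
\[
O\Big(\sum_i\chi_i(t)\exp(-ce^{q_i\re t})\Big),
\]
where $\chi_i$ is the indicator function of
$\C\setminus S(q_i,\theta)$.
\end{itemize}
This class is an algebra, stable under $\partial/\partial\z$ and under
$t\mapsto vt$ for $v>0$. Let $h\in\cQ(\z_0)$ have no negative exponents,
and put $\z_1=h_0(\z_0)$. By Taylor's formula and the chain rule,
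$f(h(\z,t),t)\in\cQ(\z_0)$ for every $f\in\cQ(\z_1)$. Likewise, a
holomorphic function of several such $h$ is in $\cQ(\z_0)$. If
$h_0'(\z_0)\neq0$, then the inverse of $\z\mapsto h(\z,t)$ is in
$\cQ(\z_1)$: its expansion is the formal inverse, and (Q2) follows by
differentiating the identity that defines it.

\begin{lemma}\label{lPL}
If $f\in\cQ(\z_0)$ and $f_s(\z_0)=0$ for all $s$, then $f(\z_0,t)=0$ for
all large real $t$.
\end{lemma}

Lemma \ref{lPL} is proved in the Appendix.

\subsection*{A group of transition maps}
On a section with coordinate $s>0$ we use the chart $\z=-\log s$. Let
$\cG$ be the set of germs $f$ at $+\infty$ that have a {\it deformation}
$f^t(\z)$ as follows. It is analytic on $\Sigma\times[0,\infty)$, where
$\Sigma=\{\re\z>C,\ |\im\z|<c\}$, it satisfies $f^0=f$, and:
\begin{itemize}
\item[(G1)] $f^t(\z)\sim\alpha\z+\beta+\sum_\nu
p_\nu(\z)e^{-\nu(\z+t)}$. Here $\alpha>0$, $\beta\in\R$, the $p_\nu$ are
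complex polynomials, and $\nu$ runs over a finitely generated semigroup
of positive numbers. The remainder after the terms $\nu\le N$ is
$O(e^{-N\re(\z+t)})$ on $\Sigma\times[0,\infty)$.
\item[(G2)] For each $\z_0\in\Sigma$, the deformation agrees for large
real $t$ with an element of $\cQ(\z_0)$.
\end{itemize}
Note that the argument of $p_\nu$ is not deformed. We call
$\alpha\z+\beta$ the {\it affine part} of $f$, and $f-\alpha\z-\beta$ a
{\it small function}. The deformations $f_2^{\alpha_1t}\circ f_1^t$ and
$(f^{t/\alpha})^{-1}$ show that $\cG$ is a group. The following
functions $g$ are small.
\begin{itemize}
\item[(E1)] A function holomorphic in some $\Omega_C$, with an expansion
$\sum c_\nu e^{-\nu\z}$ there, with exponents as in (G1). We deform it
as $g(\z+t)$.
\item[(E2)] $g(\z)=G_0(e^{-\z})$, where $G_0,G_1,\dots$ are holomorphic
on finitely many sectors covering a punctured disc, have a common
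asymptotic power series without constant term, and differ by
$O(\exp(-c|s|^{-q}))$ on the overlaps. The sector of $G_0$ must contain
the directions $-\pi-\theta<q\arg s<\theta$. Again we use $g(\z+t)$. To
get (G2), glue the $G_i$ by a partition of unity in $\arg s$ that leaves
$G_0$ unchanged on a slightly smaller sector.
\item[(E3)] The product of a small function by $\z$, and
$h(g_1,\dots,g_m)$ for small $g_i$ and $h$ holomorphic at $0$ with
$h(0)=0$.
\end{itemize}

\begin{proposition}\label{pchain}
There is $k_0$ such that every $X\in\cX_{k_0}$ is monodromic and its
Poincar\'e map, in the chart $\z$ of a suitable section, is
\[
P=f_n\circ\dots\circ f_1,
\]
where each $f_i$ is $\exp$, $\log$ or an element of $\cG$. Moreover:
\begin{itemize}
\item[(a)] the types of the factors, their affine parts and their
semigroups do not depend on $X$, and the $p_\nu$ are polynomial in $X$;
\item[(b)] the number $d_i$ of exponentials minus the number of
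logarithms among $f_1,\dots,f_i$ satisfies $d_i\ge0$ and $d_n=0$;
\item[(c)] the partial compositions $Z_i=f_i\circ\dots\circ f_1$ satisfy
$\re Z_i\to+\infty$ and $\im Z_i\to0$ as $\z\to+\infty$ along the real
axis.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Desingularization.} By the desingularization theorem, see \cite{Du}
and \cite[\S\S8--9]{IY}, a finite nonempty sequence of blow-ups at real
points has the following effect. Near each real point of the exceptional
divisor, $X_0$ becomes a monomial in the equations of the divisor times
a field with at most an elementary singular point. Since there is no
characteristic orbit, this field is tangent to the divisor and vanishes
only at its corners. Each corner is a hyperbolic or semi-hyperbolic
topological saddle.

The lifts of $x^iy^j\partial_x$ and $x^iy^j\partial_y$, divided by the
same monomial, vanish along the divisor to order at least $i+j-C$. So
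for $k_0$ large every $X\in\cX_{k_0}$ has the same desingularization,
and it differs from $X_0$ along the divisor by terms of as high an order
as we wish. In particular it is monodromic.

Fix sections near the corners, independent of $X$. The Poincar\'e map is
a composition of regular transitions, which are in $\cG$ by (E1), and of
transitions through quadrants. In coordinates $(\xi,\eta)$ at a corner,
a quadrant is $\xi,\eta>0$, and its sections are $\eta=\eta_0$ and
$\xi=\xi_0$.

{\it The corners.} We use two classical results.

(i) (Dulac, Ilyashenko; \cite{I84}, \cite[\S24]{IY}.) The transition at
a hyperbolic saddle $\xi\,d\eta/d\xi=-\eta(\lambda+\cdots)$ is
holomorphic in some $\Omega_C$. It has there an expansion
$\lambda\z+\beta+\sum p_\nu(\z)e^{-\nu\z}$ with
$0<\nu\in\N+\lambda\N$. The $p_\nu$ are constants unless the saddle is
resonant and not formally linearizable.

(ii) (Martinet, Ramis; \cite{MR1,MR2}.) A semi-hyperbolic corner can be
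written in real analytic coordinates as
\begin{equation}\label{sn}
\xi^{q+1}\,d\eta/d\xi=-\eta\big(1+a\xi^q+\xi^{q+1}r(\xi,\eta)\big).
\end{equation}
In this case put $u=\xi$. For a non-linearizable saddle with
$\lambda=l/m$ in lowest terms and resonance of order $q$, put
$u=\xi^l\eta^m$ in suitable real analytic coordinates. In both cases
there are $2q$ sectors in $u$, of opening greater than $\pi/q$, bisected
by the rays $\re u^q=0$. Over each of them a holomorphic change
$(\xi,\eta)\mapsto(\xi,\eta e^{\varphi})$, with $\varphi=O(u)$, takes
the equation to its normal form. This is \eqref{sn} with $r=0$ in the
first case, and $\xi\,du/d\xi=bu^{q+1}/(1+au^q)$ in the second. The
functions $\varphi$ have a common asymptotic expansion in powers of $u$,
and they differ by $O(\exp(-c|u|^{-q}))$ on the overlaps.

We always use the sector bisected by $q\arg u=-\pi/2$, which contains
the positive axis. The domain in (ii) depends on $X$. This does not
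affect membership in $\cG$, since moving a section amounts to composing
with a regular transition.

At a nonresonant or linearizable saddle the transition is in $\cG$ by
(i) and (E1). At the other saddles, let $\psi_1$ and $\psi_2$ be the
restrictions of $-\log(ue^{m\varphi})$ to the two sections. They are in
$\cG$ by (E2). In the normal form, when $\log\xi$ increases by $T$,
$\log u$ increases by $h(u^q,Tu^q)$, where $h$ is holomorphic and
$h(0)=0$. This is seen by taking $Tu^q$, with $u$ the initial value, as
the independent variable. So the transition is
\[
\psi_2^{-1}\circ\Big(\psi_1-h\big(e^{-q\psi_1},
(\z+\log\xi_0)e^{-q\psi_1}\big)\Big),
\]
which is in $\cG$ by (E3).

Equation \eqref{sn} has the first integral
$1/(q\xi^q)-a\log\xi-\log\eta-\varphi$, which we extend along the real
separatrices by following the orbits. Its restrictions to the two
sections are $\exp\psi_1$ and $\psi_2$, where now
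\begin{align*}
\psi_1(\z)&=q\z-\log q+\log\big(1+qe^{-q\z}
(a\z-\log\eta_0-\varphi(e^{-\z},\eta_0))\big),\\
\psi_2(\z)&=\z+1/(q\xi_0^q)-a\log\xi_0-\varphi(\xi_0,e^{-\z}).
\end{align*}
Both are in $\cG$, since $\varphi(\xi_0,0)=\int_0^{\xi_0}r(\xi,0)\,d\xi$
is real. The transition is $\psi_2^{-1}\circ\exp\circ\,\psi_1$ or its
inverse. The complete transitions are real, and (c) follows.

The components of the divisor form a tree. Hence one turn crosses each
corner equally often in the two directions, and $d_n=0$. Starting at a
section where $d_i$ is least gives (b).

{\it Dependence on $X$.} At a hyperbolic corner write
$\xi\,d\eta/d\xi=-\eta(\lambda+r_0+r_X)$, where $r_0$ comes from $X_0$.
Suppose first that $X-X_0$ is a polynomial of a given degree, with
coefficient vector $\mathbf a$. Then $r_X$ is holomorphic in $\mathbf a$
and is $O(|\mathbf a||\xi\eta|)$ while this quantity is small. Along the
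orbit of $X_0$ from $(e^{-\z},\eta_0)$, the coordinate $\eta$ decays
exponentially in $\log\xi$. So $\xi\eta=O(e^{-2\kappa\z})$ for some
$\kappa>0$, and the coefficient $\eta\,\partial_\eta r_0$ of the
variational equation for $\log\eta$ has a bounded integral.

By Gronwall's inequality the transition $f(\z;\mathbf a)$ is holomorphic
for complex $|\mathbf a|\le e^{\kappa\z}$, and there it differs from
$f(\z;0)$ by $o(1)$. Thus its affine part is constant. By Cauchy's
inequalities, for bounded $\mathbf a$ it is a polynomial in $\mathbf a$
of degree less than $N$, up to $O(e^{-N\kappa\z})$. By interpolation,
each $p_\nu$ with $\nu<N\kappa$ is polynomial in $\mathbf a$. The same
Gronwall estimate shows that Taylor terms of sufficiently high order do
not affect $p_\nu$. This argument applies also to the regular
transitions.

At a semi-hyperbolic corner, the coordinates chosen for $X_0$ give
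\eqref{sn} for every $X$, with the same $q$, $a$ and $r(\xi,0)$. The
coefficients of $r$ as a series in $\xi$, or in $\eta$, are polynomial
in $X$, and
\[
\xi^{q+1}\varphi_\xi-(1+a\xi^q+\xi^{q+1}r)\,\eta\varphi_\eta
=\xi^{q+1}r .
\]
Write $\varphi=\sum\varphi_j(\xi)\eta^j$. Then $\varphi_0$ does not
depend on $X$. For $j\ge1$,
\[
\xi^{q+1}\varphi_j'-j\big(1+a\xi^q+\xi^{q+1}r(\xi,0)\big)\varphi_j
\]
is a polynomial in the preceding $\varphi_i$ and the coefficients of
$r$. The nonzero solutions of the homogeneous equation are unbounded on
the ray $q\arg\xi=-\pi$, which lies in our sector. So the bounded
solution $\varphi_j$ depends linearly on the right-hand side, and by
induction it is polynomial in $X$.

Next write $\varphi\sim\sum\varphi^i(\eta)\xi^i$. The equation gives
$\eta(\varphi^i)'$ as a polynomial in the preceding coefficients, their
derivatives and the coefficients of $r$, while $\varphi_0$ gives
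$\varphi^i(0)$. So the $\varphi^i$ are polynomial in $X$ too. This
proves (a) for $\psi_1$ and $\psi_2$. Finally, (a) is preserved by
inversion and composition in $\cG$.
\end{proof}

\section{Deformations of the Poincar\'e map}\label{s3}

We call $d_i$ the {\it depth} of the position $i$ in the word $P$, with
$d_0=0$. Write each factor in $\cG$ as an affine map composed with a
{\it correction}, that is, an element of $\cG$ whose affine part is the
identity. An {\it excursion} is a subword $\log\circ W\circ\exp$ in
which the logarithm is the first return to the initial depth.

We may assume that {\it every excursion becomes the identity when the
corrections inside it are deleted}. Indeed, suppose that this holds for
the excursions inside $W$. Deleting the corrections then turns $W$ into
an affine map $a(\z)=\alpha\z+\beta$. Replace the excursion by
\[
(\log\circ\,a\circ\exp)\circ(\log\circ\,a^{-1}\circ W\circ\exp),
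\]
and regard the first factor, $\z+\log\alpha+\log(1+\beta
e^{-\z}/\alpha)$, as an element of $\cG$ at the outer depth. Proposition
\ref{pchain} remains true. Let $J_d$ be the set of positions of depth
$d$ in the resulting word, and $d_*$ the greatest depth.

Let $Z_i^d$ be the partial composition up to position $i$ after deleting
all the corrections of depth greater than $d$. For $j\in J_d$ put
\[
A_j=Z_j^{d-1},\qquad z_j=e^{-A_j}.
\]
Let $\exp_d$ be the $d$-th iterate of $\exp$. A germ is {\it
$d$--moderate} if, for some $C$ and all large real $\z$, it is
holomorphic in the disc of center $\z$ and radius $\exp_{d+1}(C\z)^{-C}$
and is bounded there by $\exp_{d+1}(C\z)^C$. While we work at depth $d$,
the letter $m$ stands for a bound of the form $\exp_d(C\z)^C$.

\begin{lemma}\label{lsize}
For $j\in J_d$, the germs $A_j$ and $1/A_j'$ are $(d-1)$--moderate.
Moreover $\im A_j\to0$ and $\exp_d(c\z)\le\re A_j\le\exp_d(C\z)$. In
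particular $\log m=o(\re A_j)$.
\end{lemma}

\begin{proof}
By Proposition \ref{pchain}(c) and induction along the word,
$\exp_{d_i}(c\z)\le\re Z_i\le\exp_{d_i}(C\z)$. By descending induction
on the depth, the inner word $W$ of each excursion changes its argument
by $o(1)$. So the excursion changes its own argument $Z$ by $O(e^{-Z})$.

Now compare $Z_i(\z)$ with $Z_i^{d-1}(\z')$ at the positions of depth at
most $d$, for $\z'$ close to $\z$. The omitted steps are corrections of
depth $d$ and excursions from depth $d$. They cause errors smaller than
every power of $1/m$. Near the points $Z_i(\z)$, the derivatives of the
retained steps and their reciprocals are bounded by $m$. Hence, if
$|\z'-\z|$ is at most a suitable $1/m$, the truncated word is defined
and $Z_i^{d-1}(\z')-Z_i(\z)\to0$. The lemma follows, using the chain
rule for $1/A_j'$.
\end{proof}

For a correction $f$ applied at the position $j\in J_d$ put
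\[
\gamma^t=A_j^{-1}\circ f^t\circ A_j,\qquad\gamma=\gamma^0 .
\]
Here $A_j$ is inverted on a disc of radius $1/m$, which is possible by
Lemma \ref{lsize}. We say that $\gamma$ is {\it attached} to $j$. We
also attach to $j$ the map $\gamma^{-1}$, obtained in the same way from
$f^{-1}$. Since $f\circ A_j=A_j\circ\gamma$, induction along the word
gives
\begin{equation}\label{conj}
Z_i^d=Z_i^{d-1}\circ\Gamma\qquad(d_i\le d),
\end{equation}
where $\Gamma$ is a composition of such maps. If $j\in J_{d+1}$ lies in
an excursion that starts at $i\in J_d$, then
\begin{equation}\label{next}
A_j=\alpha\,z_i^{-1}\circ\Gamma+\beta,\qquad\alpha>0,\quad\beta\in\R.
\end{equation}

We now define differential algebras $\cB_d$ of families of germs indexed
by $X$. Let $\cB_{-1}$ consist of the polynomial maps
$\cX_{k_0}\to\C[\z]$. A {\it term} of level $d$ is an expression built
from elements of $\cB_{d-1}$ and monomials $z^\mu=\exp(-\sum\mu_jA_j)$,
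$\mu\in\R^{J_d}$, using products, derivation, and composition on the
right with maps attached to $J_d$. Its {\it index} is the sum of the
$\mu$ occurring in it. Let $\cB_d$ be the complex span of the terms. By
\eqref{conj}, \eqref{next} and $1/\gamma'=(\gamma^{-1})'\circ\gamma$, we
get inductively
\[
A_j,\ 1/A_j'\in\cB_{d-1}\quad(j\in J_d),\qquad P-\z\in\cB_{d_*}.
\]

Given $v\in[0,\infty)^{J_d}$ and $t\ge0$, we {\it deform a term with
weights $v$} as follows. We replace $z^\mu$ by
$z^\mu e^{-(v\cdot\mu)t}$, and each $\gamma$ attached to $j$ by
$\gamma^{v_jt}$. The elements of $\cB_{d-1}$ are left unchanged. Put
$g=\sum p_\nu(A_j)z_j^\nu e^{-\nu t}$. Taylor's formula for
$F\circ A_j^{-1}$ gives
\begin{equation}\label{op}
F\circ\gamma^t\sim\sum_{i\ge0}\frac{g^i}{i!}
\Big(\frac1{A_j'}\frac{d}{d\z}\Big)^iF
=F+\sum_{\nu>0}z_j^\nu e^{-\nu t}D_\nu F,
\end{equation}
where the $D_\nu$ are differential operators with coefficients in
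$\cB_{d-1}$.

For the rest of this section $X$ is fixed. A {\it deformed germ} is an
analytic function $F(\z,t)$ on some $(C,\infty)\times[0,\infty)$ that
agrees, for each $\z_0>C$ and large $t$, with an element of $\cQ(\z_0)$.
Its {\it coefficients} $F_s(\z)$ are those of (Q1), and its {\it value}
is $F(\z,0)$. Deformed germs form a differential algebra. If $F$ is one,
so are
\[
F^+=F-\sum_{s\le0}F_se^{-st}\qquad\text{and}\qquad\exp(F^+).
\]
The coefficients are analytic on all of $(C,\infty)$. So Lemma \ref{lPL}
and analytic continuation in $\z$ and $t$ give the following fact.

\begin{lemma}\label{lsuff}
A deformed germ whose coefficients are all zero germs vanishes
identically. In particular its value is zero. \qed
\end{lemma}

Let $F$ be a term of level $d$ and index $\mu$. On discs of radius
$1/m$, each $z_j$ varies by a bounded factor, and the maps $\gamma^t$
move the points by less than any power of $1/m$. Induction on $d$ and on
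the construction of $F$, with Cauchy's inequalities and \eqref{op},
therefore gives the following properties.
\begin{itemize}
\item[(T1)] $F$ and its deformations are holomorphic in such discs, and
$|F|\le m|z^\mu|$ there. So the elements of $\cB_d$ are $d$--moderate.
\item[(T2)] Let $I\subset J_d$, and substitute \eqref{op} with $t=0$ for
each composition attached to $I$. The result is a series
$\sum_\nu F^\nu$, with $\nu$ in a finitely generated semigroup of
$[0,\infty)^I$. Each $F^\nu$ is a finite sum of terms of index $\mu+\nu$
with no composition attached to $I$. For every $N$, on discs of radius
$1/m$,
\[
\Big|F-\sum_{|\nu|\le N}F^\nu\Big|\le m|z^\mu|\max_{j\in I}|z_j|^N .
\]
\item[(T3)] The deformation with weights $v$ is a deformed germ. Taking
$I=\{j:v_j>0\}$, its coefficients are
$F_s=\sum_{v\cdot(\mu+\nu)=s}F^\nu$.
\end{itemize}
For (T3) one proves membership in $\cQ(\z_0)$ at all the points $\z_0$
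of the discs, using (G2) and the closure properties of $\cQ$. Since
$\z_0$ is fixed there, no uniformity in $\z_0$ is needed.

The next lemma is standard in differential algebra, see \cite{Ko}.
Analytic germs at $+\infty$ form an integral domain, and the constants
of its fraction field are the complex numbers.

\begin{lemma}\label{lexp}
Let $\cR$ be a differential $\C$--algebra of analytic germs, with
fraction field $K$. Let $G=\sum b_iE_i$ be a finite sum, where
$b_i\in\cR$ and the $E_i$ are invertible germs with $E_i'/E_i\in\cR$.
\begin{itemize}
\item[(a)] If $G\ne0$, then some linear differential operator with
coefficients in $\cR$ sends $G$ to $bE_i$, for some $i$ and some nonzero
$b\in\cR$.
\item[(b)] If $G=0$, then the terms in each class of the equivalence
relation $E_i/E_j\in K$ add up to zero.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Among the nonzero images of $G$ choose $G_1=\sum\tilde b_iE_i$ with
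the fewest terms, say with $\tilde b_1\neq0$. The image
$\tilde b_1G_1'-(\tilde b_1'+\tilde b_1E_1'/E_1)G_1$ has fewer terms, so
it is zero. Thus $G_1$ is a constant multiple of $\tilde b_1E_1$.

(b) Take a shortest $K$--linear relation among representatives of
distinct classes. Divide it by its first term and differentiate. The new
relation is shorter, so the quotient of any two terms is constant, a
contradiction.
\end{proof}

For $I\subset J_d$ let $\cB_d(I)$ be the span of the terms whose index
is supported in $I$ and whose compositions are attached to $I$. It is a
differential algebra, and $\cB_d(\emptyset)$ gives the same germs as
$\cB_{d-1}$. Fix a real sequence tending to $+\infty$ along which all
the quotients $\re A_i/\re A_j$ have limits in $[0,\infty]$. For
$I\ne\emptyset$ put
\[
a=\max_{j\in I}\re A_j,\qquad v_j=\lim\frac{\re A_j}{a}\ \ (j\in I),
\qquad v_j=0\ \ (j\notin I).
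\]
We call $v$ the {\it natural weights} of $I$. The set
$I_0=\{j\in I:v_j=0\}$ is strictly smaller than $I$.

\begin{lemma}\label{lflat}
Let $F\in\cB_d(I)$. Suppose that, along the sequence, $F$ and each of
its derivatives are $O(e^{-Na})$ for every $N$. Then all the
coefficients of $F$ for the natural weights vanish, and $F=0$.
\end{lemma}

\begin{proof}
We use induction on $d$ and on the size of $I$. All the estimates are
taken along the sequence. By (T1), the elements of $\cB_d(I_0)$ are at
most $e^{o(a)}$.

We claim that $b\in\cB_d(I_0)$ is zero if, for some $\varepsilon>0$, it
is $O(e^{-\varepsilon a})$ together with each of its derivatives. If
$I_0\ne\emptyset$, this is the induction hypothesis, because $A_j=o(a)$
for $j\in I_0$. If $I_0=\emptyset$ and $d\ge1$, it is the induction
hypothesis for $\cB_{d-1}$, because $A_j=o(a)$ for $j\in J_{d-1}$. In
the remaining case $b$ is a polynomial.

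Suppose that $F_s$ is the first nonzero coefficient. It is a finite sum
$\sum b_\mu z^\mu$ with $b_\mu\in\cB_d(I_0)$, $\mu$ supported in
$I\setminus I_0$ and $v\cdot\mu=s$. Thus $|z^\mu|=e^{-(s+o(1))a}$. By
(T2), Cauchy's inequalities and the hypothesis, $F_s$ and its
derivatives are $O(e^{-(s+2\varepsilon)a})$ for some $\varepsilon>0$.
Lemma \ref{lexp}(a) gives a nonzero $b\in\cB_d(I_0)$ that is
$O(e^{-\varepsilon a})$ together with its derivatives. This contradicts
the claim. So all the coefficients vanish, and $F=0$ by Lemma
\ref{lsuff}.
\end{proof}

\section{Proof of Theorem \ref{t1} and Corollary \ref{c2}}\label{s4}

A subset of $\cX_k$ is {\it closed} if it is the set of common zeros of
a family of polynomial functions. Finite unions and arbitrary
intersections of closed sets are closed. We must show that
$\{X:P(X)=\z\}$ is closed in some $\cX_k$.

The natural weights depend on $X$, so we shall replace them by weights
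chosen at $X_0$. The coefficients of a germ of level $d$ are then finite
sums of exponentials. Such a sum can vanish nontrivially only when some
quotients of its exponentials have a lower level. To follow these
quotients we enlarge $\cB_d$ to an algebra $\cE_d$. Each $F\in\cE_d$
will have a value $F(X)$, an analytic germ, for every $X\in\cX_{k_0}$.
There will be an $\R$--linear map $\rho:\cE_d\to\cE_d$ and, for each
$Q$, an element $e^{\rho Q}\in\cE_d$ with values $e^{(\rho Q)(X)}$.

Put $\cE_{-1}=\cB_{-1}$, and let $\rho Q$ be the constant term of the
polynomial $Q(X_0)$. Suppose that $\cE_{d-1}$ has been defined. By
Proposition \ref{pmain}(d) below, at level $d-1$, the convex hull of the
germs $(A_j-\rho A_j)(X_0)$, $j\in J_d$, does not contain $0$. Choose a
real linear form $\ell$ on the space of germs that is positive on all of
them, and put
\[
w(L)=\ell\big((L-\rho L)(X_0)\big),\qquad L\in\cE_{d-1}.
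\]
A formal finite sum $\sum b_ie^{-L_i}$, with $b_i,L_i\in\cE_{d-1}$, has
{\it weight} $s$ if $w(L_i)=s$ for all $i$.

An element of $\cE_d$ will be a family of deformed germs indexed by $X$,
{\it together with} a presentation of each coefficient $F_s$ as a formal
sum of weight $s$. The presentation must be independent of $X$, and it
must have finitely many nonzero coefficients below any bound. Such
objects are added, multiplied and differentiated in the obvious way.
Examples are:
\begin{itemize}
\item the elements of $\cE_{d-1}$, taken constant in $t$;
\item the functions $e^{-L-w(L)t}$ for $L\in\cE_{d-1}$, which we denote
by $e^{-L}$;
\item the elements of $\cB_d$, deformed with the weights
$v_j=w(A_j)>0$ and presented by (T3).
\end{itemize}

We call $\cE_{-1}$ a {\it finite} algebra of level $-1$. A finite
algebra $\cR$ of level $d$ is obtained as follows. Take a finite algebra
$\cR'$ of level $d-1$ and a finite-dimensional real subspace
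$M\subset\cR'$ containing the $A_j$, $j\in J_d$. Form the algebra
generated by $\cB_d$, $\cR'$ and the $e^{-L}$, $L\in M$. Then, finitely
many times, adjoin all the $\exp(Q^+)$ with $Q$ in a finite-dimensional
real subspace of the algebra already obtained. The presentations of the
elements of $\cR$ have $b_i\in\cR'$ and $L_i\in M$. We call $(\cR',M)$
the {\it base} of $\cR$.

Any two finite algebras of level $d$ lie in a third one, and we let
$\cE_d$ be the union of all of them. For $Q\in\cE_d$ with
$Q_0=\sum b_ie^{-L_i}$ define
\[
Q^\flat=\sum b_ie^{-\rho L_i}\in\cE_{d-1},\qquad
\rho Q=Q^\flat+Q^+,\qquad e^{\rho Q}=e^{Q^\flat}\exp(Q^+).
\]
Two properties follow at once by induction on $d$.
\begin{itemize}
\item[(F1)] A finite algebra is obtained from $\cB_d$ by finitely many
{\it exponential extensions}. Each of them adjoins a multiplicative
group of elements $E$ with $E'/E$ in the preceding algebra.
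\item[(F2)] If $W$ is a finite-dimensional subspace of a finite algebra
$\cR$, then $\cR$, $\rho W$ and $e^{\rho W}$ lie in one finite algebra.
\end{itemize}

\begin{proposition}\label{pmain}
Let $\cR$ be a finite algebra of level $d$ and $W\subset\cR$ a
finite-dimensional real subspace. There is $k$ such that:
\begin{itemize}
\item[(a)] if $X\in\cX_k$, $Q\in W$ and $e^{Q(X)}$ lies in the fraction
field of $\cR(X)$, then $(Q-\rho Q)(X)=0$;
\item[(b)] if $X\in\cX_k$, $Q\in W$ and $Q(X)=0$, then $Q(X_0)=0$;
\item[(c)] for every $F\in\cR$ the set $\{X\in\cX_k:F(X)=0\}$ is closed.
\end{itemize}
Moreover, if $d<d_*$:
\begin{itemize}
\item[(d)] $(A-\rho A)(X_0)\neq0$ for every convex combination $A$ of
the $A_j$, $j\in J_{d+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
For $d=-1$ take $k$ so large that the elements of $W$ do not depend on
$X\in\cX_k$. If the exponential of a polynomial is rational, the
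polynomial is constant. This gives (a). Statements (b) and (c) are
clear, and (d) holds because $A_j=\alpha_j\z+\beta_j$ with
$\alpha_j>0$.

Let $d\ge0$ and assume the result at level $d-1$. Let $(\cR',M)$ be the
base of $\cR$, and let $\cR''$ be a finite algebra containing $\cR'$,
$\rho M$ and $e^{\rho M}$. Take $k$ so large that (a) holds for $\cR'$
and $M$, and that (b) and (c) hold for $\cR''$ and $(1-\rho)M$. Fix
$X\in\cX_k$.

\smallskip
{\it Step 1: sums of exponentials.} Consider the real vector space
\[
\Lambda=\{L\in M:(L-\rho L)(X)=0\}.
\]
By (b), $w$ vanishes on $\Lambda$. Let $G=\sum b_ie^{-L_i}$ with
$b_i\in\cR'$ and $L_i\in M$. By (a) and Lemma \ref{lexp}(b), if $G$
vanishes at $X$, then so does the sum of its terms in each class of
$L_i$ modulo $\Lambda$. Thus the algebra of the values at $X$ of these
sums is graded by $M/\Lambda$, and the derivation preserves the grading.
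In particular, {\it nonzero values of different weights are linearly
independent}.

It follows that $G(X)=0$ if and only if there is a partition of the
indices, with an index $i_0$ chosen in each block $B$, such that all the
elements
\begin{equation}\label{blocks}
(1-\rho)(L_i-L_{i_0})\quad(i\in B),\qquad
\sum_{i\in B}b_i\,e^{-\rho(L_i-L_{i_0})}
\end{equation}
of $\cR''$ vanish at $X$. For necessity take the classes modulo
$\Lambda$ as blocks. Sufficiency is immediate.

\smallskip
{\it Step 2: exponential extensions.} Write $\widehat F=\sum F_s(X)T^s$.
These series lie in the field of series over the meromorphic germs that
have finitely many exponents below any bound. By Lemma \ref{lsuff},
$\widehat F=0$ implies $F(X)=0$. Call a differential subalgebra of $\cR$
{\it faithful} if the converse holds for its elements. We claim that an
exponential extension, inside $\cR$, of a faithful algebra $\cS$ is
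faithful.

Let $G=\sum b_iE_i$ vanish at $X$, with $b_i\in\cS$. By Lemma
\ref{lexp}(b), after splitting $G$ and dividing by one of the $E_i$, we
may assume that $E_i(X)=B_i(X)/B(X)$, where $B_i,B\in\cS$ have nonzero
values. The element $B_i'B-B'B_i-(E_i'/E_i)B_iB$ of $\cS$ vanishes at
$X$, so its series is zero. Hence
\[
\widehat B_i=\Big(\sum_r c_rT^r\Big)\widehat{BE_i},\qquad c_r\in\C .
\]
The coefficient of $T^s$ on the left has weight $s$. On the right it is
$\sum_r c_r(BE_i)_{s-r}(X)$. By Step 1, $c_r=0$ for $r\ne0$. Lemma
\ref{lsuff} now gives $B_i(X)=c_0B(X)E_i(X)$, so $c_0=1$. Therefore
$\widehat B\,\widehat G$ is the series of $\sum b_iB_i$. This element of
$\cS$ vanishes at $X$, and so $\widehat G=0$.

\smallskip
{\it Step 3: $\cR$ is faithful.} By (F1) and Step 2 it suffices to treat
$\cB_d$. We show that $\cB_d(I)$ is faithful by induction on the size of
$I$. This is clear for $I=\emptyset$, when nothing depends on $t$.

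Let $F\in\cB_d(I)$ vanish at $X$. By Lemma \ref{lflat}, its coefficients
for the natural weights of $I$ vanish at $X$. They belong to the algebra
generated by $\cB_d(I_0)$ and the monomials $z^\mu$. This algebra is
faithful by induction and Step 2, so their series are zero. But
$\widehat F$ is the sum of these series. Indeed, both are obtained by
substituting \eqref{op} for every composition, and the sum is finite in
each weight because all the $w(A_j)$ are positive. Hence
$\widehat F=0$.

\smallskip
{\it Step 4: proof of {\rm(c)} and {\rm(b)}.} By Step 3, $F(X)=0$ if and
only if $F_s(X)=0$ for all $s$. By \eqref{blocks} and (c) for $\cR''$,
each of these conditions defines a finite union of closed sets. This
proves (c), with $k$ independent of $F$.

Since $W$ has finite dimension, finitely many of the conditions
$Q_s(X_0)=0$ define the subspace $\{Q\in W:Q(X_0)=0\}$. For these $s$,
for all $Q\in W$ and for all partitions, the elements \eqref{blocks}
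associated with $Q_s$ lie in one finite-dimensional subspace of $\cR''$.
Enlarge $k$ so that (b) holds for this subspace. If $Q(X)=0$, then for
each of these $s$ the elements of some partition vanish at $X$, and
hence at $X_0$. So $Q(X_0)=0$.

\smallskip
{\it Step 5: proof of {\rm(a)}.} Let $e^{Q(X)}=B_2(X)/B_1(X)$ with
$B_1,B_2\in\cR$. By Step 3,
\[
\widehat Q'\,\widehat B_1\widehat B_2
=\widehat B_2'\widehat B_1-\widehat B_1'\widehat B_2 .
\]
Let $\beta_1,\beta_2$ be the first nonzero coefficients of
$\widehat B_1,\widehat B_2$. Comparing the lowest terms we get, at $X$,
\[
Q_s'=0\quad(s<0),\qquad
Q_0'\beta_1\beta_2=\beta_2'\beta_1-\beta_1'\beta_2 .
\]
Constants have weight $0$, so $Q_s(X)=0$ for $s<0$.

Give $M/\Lambda$ a total order compatible with addition. The highest and
the lowest homogeneous components of the second identity show that
$Q_0'$ has no component of nonzero degree. The components of $Q_0$ of
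nonzero degree are therefore constant, and hence zero. Replacing
$e^{-L}$ by $e^{-\rho L}$ multiplies all the terms of one class modulo
$\Lambda$ by the same germ, and this germ is $1$ for the zero class.
Thus $Q^\flat(X)=Q_0(X)$, and $Q(X)=Q^\flat(X)+Q^+(X)=(\rho Q)(X)$.

\smallskip
{\it Step 6: proof of {\rm(d)}.} By \eqref{next}, the expansion of $A_j$
begins with $\alpha z_i^{-1}$, of weight $-w(A_i)<0$. So the first
coefficient of $A$ has negative weight and is a positive combination of
germs $z_i^{-1}$. Their arguments tend to $0$ by Lemma \ref{lsize}, so
this coefficient is not zero at $X_0$. The value of $A-\rho A$ is the
sum of this coefficient and of finitely many germs of larger weights.
Apply Step 1 at $X=X_0$, with a base large enough to contain these
presentations. It gives $(A-\rho A)(X_0)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Apply Proposition \ref{pmain}(c) to $P-\z\in\cB_{d_*}$. It shows that
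the centers form a closed subset of some $\cX_k$. Take the real and
imaginary parts of the polynomials defining it. By Hilbert's basis
theorem, those involving a given finite set of coefficients can be
replaced by finitely many. This gives the sequence $V_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
For (a), some $V_j(X_0)$ is nonzero, and it depends only on a finite
jet. Statement (b) is Hilbert's basis theorem.

For (c), let $Y$ be formally orbitally equivalent to $X_0$, and truncate
the formal change of variables and the formal unit at a high order. This
transforms $Y$ into a field of $\cX_{k_0}(X_0)$, so $Y$ is monodromic.
It also transforms $X_0$ into centers that share with $Y$ jets of
arbitrarily high order. By (a), $Y$ has a center.

For (d), truncate also the formal reversible field. We obtain fields
that share with $X_0$ jets of arbitrarily high order and are
analytically orbitally equivalent to reversible ones. They are
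monodromic, so by symmetry they have centers. Now apply (a).
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s5}

We start from an explicit center and add different constants to its
first integral on different sides of the origin. Let $(r,\theta)$ be
polar coordinates and put
\[
H=\frac1r\exp\Big(\frac{y^2}{2r^4}+\arg(x^2+iy)\Big),\qquad
\varpi=\frac{dH}{H},
\]
with the argument taken in $[-\pi/2,\pi/2]$. The function $H$ is
analytic on $\R^2\setminus\{0\}$, and $r^6(x^4+y^2)\varpi$ is a
polynomial form. Put $v=y/x^2$. The function
\[
z=x\sqrt{1+x^2v^2}\,
\exp\Big(\arctan\frac1v-\frac{v^2}{2(1+x^2v^2)^2}\Big)
\]
is holomorphic for $|x|<\delta$, $2<|v|<4$, if $\delta$ is small. It
satisfies $dz/z=-\varpi$ and, at real points,
\begin{equation}\label{jump}
Hz=\sgn(x)\,e^{\sgn(y)\pi/2}.
\end{equation}

Split its Laurent series in $v$ as $z=\phi_1-\phi_2$. Here $\phi_1$ is
holomorphic in $(x,v)$ for $|v|<4$, and $\phi_2$ is holomorphic in
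$(x,1/v)$ for $|1/v|<1/2$. Both have real coefficients and are divisible
by $x$. The forms $d\phi_i+(1+\phi_i)\varpi$ agree on the overlap,
because $dz+z\varpi=0$. Their domains $|y|<4|x|^2$ and $|y|>2|x|^2$
cover a punctured neighborhood of the origin in $\C^2$, so they define
one form $\omega$ there. By Hartogs' theorem, $r^6(x^4+y^2)\omega$
extends holomorphically to the origin. Write it as $a\,dx+b\,dy$, and
let $X=b\,\partial_x-a\,\partial_y$. This is a real analytic vector
field.

In the punctured real plane the form $H\omega$ is closed, since it
equals $d\big(H(1+\phi_i)\big)$ on the two domains. Adding the four
jumps \eqref{jump} shows that its period around the origin is
$4\sinh(\pi/2)$. So $X$ has a multivalued first integral $I$ with
\[
I(r,\theta+2\pi)=I(r,\theta)+4\sinh(\pi/2),
\]
and $I/H\to1$ as $r\to0$, uniformly for bounded $\theta$. We have
\[
\varpi(r\partial_r)=-1-\frac{y^2}{r^4}-\frac{v}{1+v^2}\le-\frac12 .
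\]
Also $\phi_i$ and $r\partial_r\phi_i$ are $O(x)$, on $|v|\le3$ for $i=1$
and on $|v|\ge3$ for $i=2$. Hence, near the origin,
\begin{equation}\label{rad}
r\,\partial_rI\le-H/4 .
\end{equation}

Thus $X$ is transversal to the rays, and the singular point is isolated.
Since $H\to\infty$ at the origin, no orbit reaches it with bounded
$\theta$, so it is monodromic. The counterclockwise Poincar\'e map of a
ray satisfies
\[
I(\Pi(r),\theta)=I(r,\theta)-4\sinh(\pi/2).
\]
By \eqref{rad}, $0<\Pi(r)-r\le C/H(r,\theta)$. Therefore the origin is a
focus. The bound $1/H\le C\exp(-\sin^2\theta/(2r^2))$ gives (a).

For (b) consider $X_\pm=X\pm r^{2k}(x\partial_x+y\partial_y)$. For large
$k$ these fields are monodromic by Proposition \ref{pchain}. They have
the same angular speed $\dot\theta$ as $X$, which is bounded and does
not vanish off the origin. Along their orbits
\[
dI/d\theta=\pm r^{2k+1}\partial_rI/\dot\theta .
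\]
This derivative has a constant sign. For $\pi/4\le\theta\le3\pi/4$ its
modulus is at least $c\,r^{2k}H$, which tends to infinity as $r\to0$. So
near the origin the variation of $I$ in one turn exceeds the period in
absolute value. The displacements of $X_+$ and $X_-$ are then nonzero
and have opposite signs. Hence one of these fields has a stable focus
and the other an unstable focus. \qed

\section{Appendix: Proof of Lemma \ref{lPL}}

We first prove an estimate in a half-plane. Let $h$ be bounded and $C^1$
on $\re\sigma\ge0$, with $h=O(e^{-N\sigma})$ on the positive axis for
every $N$. Let $M$ be convex and increasing on $[0,\infty)$, with
$M(0)=0$ and $M(x)/x\to\infty$. We claim that
\begin{equation}\label{half}
|\bar\partial h|\le C(1+|\sigma|)^{-3}e^{-M(\re\sigma)}
\quad\Longrightarrow\quad h=O(e^{-M(\re\sigma)}),
\end{equation}
and that $h=0$ if $\bar\partial h=0$.

For $N\ge0$ put $M^*(N)=\sup_{x\ge0}(Nx-M(x))$ and $g=he^{N\sigma}$.
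Then $|\bar\partial g|\le C(1+|\sigma|)^{-3}e^{M^*(N)}$. So the Cauchy
transform $u$ of $\bar\partial g$ over the half-plane is continuous and
bounded by $Ce^{M^*(N)}$, with $C$ independent of $N$. The function
$g-u$ is holomorphic, of exponential type, and bounded on the positive
and the imaginary axes. By the Phragm\'en--Lindel\"of theorem it is
bounded in both quadrants. It is therefore bounded in the half-plane by
its supremum on the imaginary axis. Hence
\[
|h|\le Ce^{M^*(N)-N\re\sigma}.
\]
Minimizing over $N$ gives \eqref{half}. If $\bar\partial h=0$, then
$u=0$, and the same argument gives $|h|\le Ce^{-N\re\sigma}$ for all
$N$. So $h=0$.

Now write $f(t)=f(\z_0,t)$, which is $O(e^{-N\re t})$ for every $N$. Let
$q_1<\dots<q_r$ be the numbers in (Q2); we may assume that $r\ge1$. The
strips $S(q_j,\theta)$ decrease with $j$. We prove by induction that
\begin{equation}\label{decay}
f=O\big(\exp(-e^{\kappa\re t})\big)\quad\text{on }\im t=\pi/(2q_j),
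\quad\text{for every }\kappa<q_j .
\end{equation}

For $C_1$ large, $t=\sigma+C_1\sqrt{\sigma+1}$ maps the half-plane into
the domain of $f$, and $\re t\ge\re\sigma+c\sqrt{|\sigma+1|}$. So
\eqref{half} applies to $h(\sigma)=f(t)$ with $M(x)=c(e^{q_1x}-1)$. On a
horizontal line we have $\re\sigma=\re t-O(\sqrt{\re t})$, and
\eqref{decay} follows for $j=1$.

Assume \eqref{decay} for $j$. Put $q=\pi q_j/(\pi+\theta)<q_j$ and, for
$C_2$ large,
\[
h(\sigma)=f(t),\qquad
t=\frac{i\pi}{2q_j}+\frac1q\log(\sigma+C_2).
\]
The half-plane is mapped into the strip
$-\theta/2\le q_j\im t\le\pi+\theta/2$, where $\chi_1,\dots,\chi_j$
vanish. Taking $\kappa>q$ in \eqref{decay} shows that
$h=O(e^{-N\sigma})$ on the positive axis for every $N$.

If $j<r$, then \eqref{half} applies with $M(x)=cx^{q_{j+1}/q}$. The line
$\im t=\pi/(2q_{j+1})$ is interior to the strip, so on it
$\re\sigma\ge ce^{q\re t}$. This gives \eqref{decay} for $j+1$. If
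$j=r$, then $h$ is holomorphic, and so $h=0$. The strip contains the
real axis, and the lemma is proved. \qed

\end{document}
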